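\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\x}{\times}
\newcommand{\dd}{\partial}

\title{Symplectic criteria for overtwistedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any contact manifold $Y$, we prove that $Y\x\C^k$ is overtwisted for some $k$ if and only if Gromov's non-squeezing theorem fails, by any amount, in a stabilization of the symplectization of $Y$. These conditions are also equivalent to the degeneracy of Hofer's norm and to the existence of an exact Lagrangian torus. The proof finds the exact size at which a neighborhood of an overtwisted tube becomes stably overtwisted. It also derives Gromov's theorem from the tightness of the standard contact structure.
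\end{abstract}

\maketitle

\section{Introduction}

Overtwisted contact structures obey an $h$--principle in every dimension \cite{BEM}, and Casals, Murphy and Presas showed that several flexible objects in a contact manifold each force it to be overtwisted \cite{CMP}. The opposite class is less understood. Above dimension three, tightness is a negative property, the absence of a certain disk. Rigidity theorems are proved under other hypotheses, such as the existence of a filling or the absence of contractible Reeb orbits, which give control over holomorphic curves.

This article shows that tightness is enough, provided it persists under products with $\C^k$. Under that hypothesis alone, the symplectization satisfies the non-squeezing theorem with the sharp constant, has a non-degenerate Hofer norm, and contains no exact Lagrangian torus. Without it, all three statements fail after stabilization.

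\subsection{The main theorem}
Let $\la_0$ be the radial Liouville form on $\C^m$ and put $\mu(w)=\pi|w|^2$. We write $B^{2m}(a)=\{\mu\le a\}$ and $D(a)=B^2(a)$. Contact manifolds are connected and cooriented, and they need not be compact. For $(Y,\ker\alpha)$, the product $Y\x\C^k$ carries the contact form $\alpha+\la_0$, and $SY=(\R_+\x Y,s\alpha)$ is the symplectization.

\begin{thm}\label{thm:main}
Let $Y$ be a contact manifold of dimension $2n-1\geq3$, and set $X_k=SY\x\C^k$. The following conditions are equivalent:
\begin{enumerate}
\item[1.] For some $k$, the contact manifold $Y\x\C^k$ is overtwisted.
\item[2.] For some $k$ and some $a>1$, the ball $B^{2n+2k+2}(a)$ embeds symplectically in $X_k\x D(1)$.
\item[3.] For some $k$, every ball $B^{2n+2k+2}(a)$ embeds symplectically in $X_k\x D(1)$.
\item[4.] For some $k$, there is an embedded ball $B^{2n+2k}(a)\subset X_k$ with displacement energy less than $a/2$.
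\item[5.] For some $k$, Hofer's pseudo-norm on $X_k$ is degenerate.
\item[6.] For some $k$, there is a closed exact Lagrangian torus in $X_k$.
\end{enumerate}
\end{thm}

We call $Y$ \emph{stably overtwisted} if these conditions hold, and \emph{stably tight} otherwise.

\begin{remark}\label{rmk:k}
A bounded number of stabilizations controls $SY$ itself. If $Y\x\C^{n+4}$ is tight, then $SY\x D(1)$ has Gromov width $1$ and Hofer's norm on $SY$ is non-degenerate. If $Y\x\C^3$ is tight, then $SY$ contains no exact Lagrangian torus. We do not claim that the stabilizations can be removed.
\end{remark}

The sharp constant in the second item comes from one explicit model. For $\zeta\in\C$ write $\rho=\mu(\zeta)$, and let $\theta\in\R/\Z$ be its angle. The \emph{overtwisted tube} is
$$N=\{(z,\zeta)\in\R\x\C:\rho<5\pi/4\},\qquad \alpha_N=\cos\rho\,dz+\sin\rho\,d\theta .$$
Its Reeb field $\cos\rho\,\dd_z+\sin\rho\,\dd_\theta$ is complete. The closed Reeb orbits lie on $\{\rho=\pi/2\}$ and have period $1$.

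\begin{thm}\label{thm:tube}
\begin{enumerate}
\item[(a)] If $A<1$, then $N\x D(A)$ admits a contact embedding in the standard $\R^5$.
\item[(b)] If $a>1$ and $m\geq1$, then the standard Legendrian unknot in $N\x B^{2m}(a)\x\C^m$ is loose. In particular this manifold is overtwisted.
\end{enumerate}
\end{thm}

\subsection{The statement of Theorem \ref{thm:main}}
Items 2--6 negate theorems that hold in $\C^n$. Non-squeezing and the absence of closed exact Lagrangians are due to Gromov \cite{Gr}. The norm is due to Hofer \cite{Ho}. Lalonde and McDuff \cite{LM} derived the bound $a/2$ on displacement energy from non-squeezing.

Theorems 1.1 and 1.4 of \cite{LM} state that bound, and non-squeezing, for all symplectic manifolds, with no condition at infinity. The implication $(1)\Rightarrow(3)$ shows that they do not hold in that generality, and Theorem \ref{thm:main} gives the correct statement for stabilized symplectizations. We have not isolated the step of their proof at which a condition at infinity is needed. Nothing here concerns closed symplectic manifolds, and from \cite{LM} we use only the elementary folding construction of its Section 2.

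Exact Lagrangians in symplectizations were first found by Muller \cite{Mul}. The implication $(1)\Rightarrow(6)$ is Murphy's theorem \cite{Mu2}; see \cite{DR} for dimension four. The implication $(6)\Rightarrow(1)$ is a stable converse. Its proof passes through a plastikstufe with toric core, an object studied by Adachi \cite{Ad} and Huang \cite{Hu}, and we prove directly the statement that we need.

The relevance of the size of a contact neighborhood was discovered by Niederkr\"uger and Presas \cite{NP}. Large neighborhoods of overtwisted submanifolds are overtwisted \cite{CMP}, small ones are tight \cite{HMP}, and overtwisted $3$--spheres embed in the standard $5$--sphere \cite{EF}. A notion of size for overtwisted disks is studied in \cite{dPN}. Theorem \ref{thm:tube} makes the small and large regimes meet, with a disk on one side and a ball on the other.

\subsection{The argument for Theorem \ref{thm:main}}
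The central implication is $(2)\Rightarrow(1)$, in which the tube serves as a measuring device. Suppose that a ball $B(a)$ embeds in $X_k\x D(A)$, with $A<1<a$. Multiplying by $N$ gives contact embeddings
$$N\x B(a)\ \hookrightarrow\ N\x D(A)\x X_k\ \hookrightarrow\ \R^5\x X_k\ \hookrightarrow\ Y\x\C^{k+3}.$$
The middle arrow is Theorem \ref{thm:tube}(a), and the left side is stably overtwisted by Theorem \ref{thm:tube}(b). The implication $(6)\Rightarrow(1)$ uses the same chain, with a neighborhood of a torus in place of the ball.

For $(1)\Rightarrow(3)$ we construct a compact Weinstein domain which embeds smoothly in Euclidean space and whose product with some $\C^j$ has infinite Gromov width. The $h$--principle for Lagrangian caps \cite{EM} places this domain in an overtwisted symplectization.

\subsection{Organization}
Section \ref{sec:pre} collects background. Sections \ref{sec:thin} and \ref{sec:thick} prove the two parts of Theorem \ref{thm:tube}. Section \ref{sec:tori} treats tori, and Section \ref{sec:balls} constructs large balls. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:app} gives applications.

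\section{Preliminaries}\label{sec:pre}

\subsection{Products}
The product of a contact manifold $(M,\alpha)$ and an exact symplectic manifold $(X,\la)$ carries the contact form $\alpha+\la$. We denote the Liouville flow of $X$ by $\psi_t$ and the Reeb flow of $\alpha$ by $R^t$. Rescaling $\C^k$ by $\sqrt s$ identifies $S(Y\x\C^k)$ with $X_k$, so the Liouville flow of $X_k$ is complete.

\begin{lemma}\label{lem:prod}
\begin{enumerate}
\item[(a)] If the Liouville flow of $X$ is complete, a contact embedding $M\to M'$ induces a contact embedding $M\x X\to M'\x X$.
\item[(b)] If the Reeb flow of $\alpha$ is complete, an embedding $\iota:X\to X'$ with $\iota^*\la'=\la+dh$ induces a contact embedding $M\x X\to M\x X'$.
\item[(c)] There is a contact embedding $\R^{2j+1}\x SY\to Y\x\C^{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the embedding $i$ satisfies $i^*\alpha'=f\alpha$, use $(y,x)\mapsto(i(y),\psi_{\log f(y)}(x))$.

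(b) Use $(y,x)\mapsto(R^{-h(x)}(y),\iota(x))$.

(c) The form on the source is $dz+\la_0(w)+s\alpha$. Send $(z,w,s,y)$ to $(y,w/\sqrt s,w_0)$, where $w_0\in\C$ has angle $(\arctan z)/2\pi$ and $\mu(w_0)=2\pi(1+z^2)/s$. The pull-back of $\alpha+\la_0$ is $1/s$ times the form on the source.
\end{proof}

\subsection{Loose Legendrians}
A Legendrian is loose if it has a chart which is the product of a zigzag in $\R^3$ and a Lagrangian disk, the latter having a sufficiently large neighborhood \cite{Mu1}, \cite[Section 7.7]{CE}. A Legendrian in the complement of an overtwisted disk is loose \cite{MNPS,CMP}.

\begin{thm}[{\cite[Theorems 1.1 and 3.2]{CMP}}]\label{thm:CMP}
A contact manifold of dimension at least five is overtwisted if and only if its standard Legendrian unknot is loose. If $M$ is overtwisted, so is $M\x\C$.
\end{thm}

\begin{lemma}\label{lem:kink}
Let $\Gamma\subset(\R\x\C,dz+\la_0)$ be a Legendrian line whose projection to $\C$ is a proper immersion with a single, transverse, double point. Assume that the two unbounded complementary regions have infinite area. Let $\Delta\subset\C^r$ be a Lagrangian plane, $r\geq1$. For $R$ large, $\Gamma\x\Delta$ has a loose chart inside $\R\x\C\x B^{2r}(R)$.
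\end{lemma}

\begin{proof}
By Moser's argument, an area preserving diffeomorphism takes the projection to a rescaling of the nodal cubic $t\mapsto(t^3-t,t^2)$. It lifts to a strict contactomorphism, and the Legendrian lift of the cubic is the standard zigzag. Hence $\Gamma\x\Delta$ has a relatively compact loose chart in $\R\x\C\x\C^r$.
\end{proof}

\subsection{Hofer's norm}
For a compactly supported Hamiltonian diffeomorphism $\phi$, let $\|\phi\|$ be the infimum of $\max H-\min H$ over compactly supported Hamiltonians generating $\phi$ in time one. The displacement energy $e(K)$ is the infimum of $\|\phi\|$ over all $\phi$ with $\phi(K)\cap K=\emptyset$. Conjugation by $\psi_t$ multiplies norms by $e^t$. We use two facts, both proved by elementary arguments in an arbitrary symplectic manifold $X$.
\begin{itemize}
\item[(H1)] If $f$ and $g$ are supported in $K$, then $\|[f,g]\|\le4e(K)$ \cite{EP}.
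\item[(H2)] If a ball $B^{2m}(a)\subset X$ has displacement energy $e$, then $B^{2m+2}(a)$ embeds in $X\x D(e+a/2+\e)$ for every $\e>0$ \cite[Remark 2.3]{LM}.
\end{itemize}

\subsection{Lagrangian caps}
A \emph{formal symplectic embedding} is a smooth embedding together with a homotopy from its differential to a symplectic bundle map, through injective bundle maps. Formal isotropic embeddings are defined in the same way.

\begin{thm}[{\cite[Theorem 2.2]{EM}}]\label{thm:caps}
Let $X$ be a symplectic manifold of dimension $2m\geq8$ with a negative Liouville end. Let $f:\R^m\to X$ be a proper formal Lagrangian embedding which, outside a compact set, is the Lagrangian cylinder over a loose Legendrian sphere in that end. Then a compactly supported isotopy takes $f$ to a Lagrangian embedding in the same formal class.
\end{thm}

\section{Thin neighborhoods of the tube}\label{sec:thin}

We prove Theorem \ref{thm:tube}(a) by constructing a homogeneous embedding of symplectizations. Put $p=s\cos\rho$ and $v=s\sin\rho$. The symplectization of $N\x D(A)$ is
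$$\Omega=\{\mu(w)\le As\}\subset SN\x\C,\qquad \la=p\,dz+v\,d\theta+\la_0(w).$$
The target will be $T^*\R\x\C^2$, with the form $p\,dz+\la_0$. On $\{\rho<\pi\}$, the map
$$\Pi(z,p,\theta,v,w)=\big(z,p,\sqrt{v/\pi}\,e^{2\pi i\theta},w\big)$$
is an embedding which preserves the Liouville forms. It cannot be continued past $v=0$, so we first move the rest of $\Omega$ into $\{v>0\}$.

\begin{proof}[Proof of Theorem \ref{thm:tube}(a)]
Regard $\Omega_-=\Omega\cap\{p<0\}$ as a subset of
$$Q=\{(z,p,\theta,v,w):p<0,\ v\in\R\},$$
and note that $\Pi$ embeds $Q\cap\{v>0\}$. On $Q$ use the coordinates $\nu=v-\mu(w)$ and $w'=e^{2\pi i\theta}w$, in which $\la=p\,dz+\nu\,d\theta+\la_0(w')$.

Choose a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a constant $C>0$ put $\beta(p,\nu)=C|p|^{1/2}\chi(\nu/|p|)$. With $y=\operatorname{Im}w'$, define a diffeomorphism of $Q$ by
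$$\Theta(z,p,\theta,\nu,w')=(z-y\,\dd_p\beta,\ p,\ \theta-y\,\dd_\nu\beta,\ \nu,\ w'+\beta).$$
It adds $\frac12(\beta\,dy-y\,d\beta)$ to $\la_0(w')$. Since $\beta$ is homogeneous of degree $1/2$, Euler's identity shows that it subtracts the same form from $p\,dz+\nu\,d\theta$. Thus $\Theta^*\la=\la$.

We claim that $\Theta(\Omega_-)\subset\{v>0\}$ for $C$ large. The value of $v$ at the image of a point is $\nu+\mu(w'+\beta)$, which is positive if $\nu>0$. Consider a point of $\Omega_-$ with $\nu\le0$. There $\sin\rho\le A$, and therefore
$$|p|\geq cs,\qquad c=\min\big(\sqrt{1-A^2},1/\sqrt2\big)>0 .$$
It follows that $\mu(w')\le|p|/c$ and $|\nu|\le2|p|/c$, while $\beta=C|p|^{1/2}$. A large $C$, depending only on $c$, gives $\mu(w'+\beta)>|\nu|$. This proves the claim.

On $\Omega$ we have $\nu\geq(\sin\rho-A)s$. Since $A<1$, this exceeds $2|p|$ near $\rho=\pi/2$, so $\Theta$ is the identity there. Hence the map equal to $\Pi$ on $\{p\geq0\}$ and to $\Pi\circ\Theta$ on $\Omega_-$ is smooth. It preserves $p$ and is injective on each piece, so it is an embedding. It preserves the Liouville forms, commutes with the Liouville flows, and avoids the fixed points of the flow in the target. It therefore descends to a contact embedding
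$$N\x D(A)\longrightarrow\big(\R\x S^4,\ p\,dz+\la_0\big),\qquad S^4\subset\R_p\x\C^2 .$$

It remains to identify the target. The diffeomorphism $(z,p,w)\mapsto(e^zp,e^{z/2}w)$ from $\R\x S^4$ to $\R^5\setminus\{0\}$ pulls the standard form back to $e^z(p\,dz+dp+\la_0)$. The forms $p\,dz+\tau\,dp+\la_0$, for $\tau\in[0,1]$, all define the same volume form and are invariant under translation in $z$. Gray stability on $S^1\x S^4$ shows that their kernels are isotopic.
\end{proof}

\section{Thick neighborhoods of the tube}\label{sec:thick}

To prove Theorem \ref{thm:tube}(b) we push a Legendrian unknot once around an overtwisted disk, with a Hamiltonian of oscillation close to $1$. We then suspend this isotopy over the diagonal of a ball. Isotopies across an overtwisted disk are used to produce loose charts in \cite{MNPS}; the point here is to do so without any loss of area.

\subsection{A Legendrian isotopy in the tube}
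Lift $\theta$ to $\R$ on the region $\{\rho>0\}$. The functions
$$f=z\cos\rho+\theta\sin\rho,\qquad f'=-z\sin\rho+\theta\cos\rho$$
satisfy $\alpha_N=df-f'd\rho$, so they identify the resulting cover with $J^1(0,5\pi/4)$. Writing $v=\tan\rho$, the $1$--jet of a function $\cos\rho\cdot G(v)$ is the curve
\begin{equation}\label{eq:jet}
(z,\theta)=\big(G(v)-vG'(v),\ G'(v)\big).
\end{equation}

Fix a function $K$ on $[1,\infty)$, smooth for $u>1$, such that $K(u)=(u-1)^{3/2}$ near $u=1$, $K''>0$ on $(1,2)$, and $K(u)=u-\kappa$ for $u\geq2$. Then $1<\kappa<2$. For small $\e>0$, define $\rho_1\in(0,\pi/4)$ and $\rho_2\in(\pi,5\pi/4)$ by $\tan\rho_1=\e$ and $\tan\rho_2=(2\kappa-1)\e$, and set
$$g(\rho)=\begin{cases}\e\cos\rho\cdot K(v/\e),&\rho_1\le\rho<\pi/2,\\ -\e\cos\rho\cdot K(2\kappa-v/\e),&\pi/2<\rho\le\rho_2.\end{cases}$$
Both expressions equal $\sin\rho-\kappa\e\cos\rho$ near $\pi/2$. We have $0\le g\le1+4\e$, and $g^{2/3}$ is smooth, with simple zeros at $\rho_1$ and $\rho_2$ and no others. For $t>0$, the $1$--jets of $\pm tg/2$ join to form a closed Legendrian curve. Let $\gamma_t:S^1\to N$ be its projection, parametrized so that $\rho$ does not depend on $t$.

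\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item[(i)] Each $\gamma_t$ is embedded.
\item[(ii)] The function $h=\alpha_N(\dd_t\gamma_t)$ on $S^1$ is independent of $t$, and $\max h-\min h\le1+4\e$.
\item[(iii)] Let $1<T<2$. In the coordinates $(z/\e,v/\e,\theta)$ on $\{\rho<\pi/2\}$, the curve $\gamma_T$ is a line $\Gamma$ as in Lemma \ref{lem:kink}, independent of $\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We check from \eqref{eq:jet} that $z<0$ along the $1$--jet of $g$ over $(\rho_1,\rho_2)$. For $\rho<\pi/2$ we have $z=\e(K(u)-uK'(u))$ with $u=v/\e$, which is negative by convexity. For $\pi/2\le\rho\le\pi$ we have $z=-\kappa\e$. For $\rho>\pi$ we have $z=-\e K-vK'$ with $v>0$. So the two sheets of $\gamma_t$ are separated by the sign of $z$, and each is a graph over $\rho$.

(ii) We have $h=\pm g/2$.

(iii) On this region $\alpha_N/\cos\rho=dz+v\,d\theta$, which is the standard form with $v$ as area coordinate. In the rescaled coordinates the curve is
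$$\Big(\pm\tfrac T2\big(K(u)-uK'(u)\big),\ u,\ \pm\tfrac T2K'(u)\Big),\qquad u\geq1 .$$
The projections of the two branches cross exactly when $TK'(u)$ is a positive integer. This happens once, at some $u\in(1,2)$, and the crossing is transverse because $K''>0$. For $u\geq2$ the branches project to two distinct rays.
\end{proof}

\subsection{Suspension over the diagonal}

\begin{proof}[Proof of Theorem \ref{thm:tube}(b)]
After complex conjugation in the last factor, our manifold is
$$P=N\x B^{2m}(a)\x\C^m,\qquad\alpha_N+\la_0(x)-\la_0(w).$$
Let $\Delta=\{x=w\}$. Since $a>1$, we can fix $T\in(1,2)$, $\delta>0$ and $b<a$ with $T+\delta<b$. From now on $\e$ is so small that
\begin{equation}\label{eq:room}
(1+4\e)T<b-\delta .
\end{equation}

\emph{Step 1: the unknot.} With $q=(x+w)/2$, the form $\la_0(x)-\la_0(w)$ differs from the canonical form of $T^*\R^{2m}_q$ by the differential of a function vanishing on $\Delta$. By Lemma \ref{lem:prod}(b), a neighborhood of $\{z=\theta=0,\ \rho>0\}\x\Delta$ is identified with a neighborhood of the zero section in $J^1((0,5\pi/4)\x\R^{2m})$.

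Choose $b<b'<b''<a$. Let $\chi(q)$ be a smooth function of $\mu(q)$ which vanishes for $\mu\le b'$, has positive derivative for $\mu>b'$, and exceeds $\max g^{2/3}$ at $\mu=b''$. The set $\{(\rho,q):\chi(q)\le g(\rho)^{2/3}\}$ is a smooth ball. Over it consider the front
$$\pm\tfrac{t_0}2\big(g(\rho)^{2/3}-\chi(q)\big)^{3/2}.$$
For small $t_0>0$ this is a flying saucer close to the zero section, and so it defines a standard Legendrian unknot $\Lambda_0\subset P$. For $t_0$ small enough, $\Lambda_0$ coincides with $\gamma_{t_0}\x\Delta$ on $\{\mu(w)\le b\}$.

\emph{Step 2: the isotopy.} By \eqref{eq:room} there is a non-increasing smooth function $t_1(\mu)$, equal to $T$ for $\mu\le\delta$ and to $t_0$ near $\mu=b$, with $(1+4\e)|t_1'|<1$. For $\tau\in[0,1]$ put $t_\tau=t_0+\tau(t_1-t_0)$. Define $\Phi_\tau:S^1\x B^{2m}(b)\to P$ by
$$\Phi_\tau(\sigma,w)=\Big(R^{-\mu c}\big(\gamma_{t_\tau(\mu)}(\sigma)\big),\ e^{2\pi ic}w,\ w\Big),\qquad \mu=\mu(w),\quad c=h(\sigma)\,t_\tau'(\mu).$$
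The first component pulls $\alpha_N$ back to $c\,d\mu-d(\mu c)=-\mu\,dc$. The other two pull $\la_0(x)-\la_0(w)$ back to $\mu\,dc$. Hence $\Phi_\tau$ is Legendrian.

It is also injective. Two points with the same image have the same $w$. If $w=0$, then $c=0$ at both. Otherwise their values of $c$ differ by an integer, and this difference has modulus at most $(1+4\e)|t_\tau'|<1$. In either case the values of $c$ agree, and Lemma \ref{lem:gamma}(i) shows that the values of $\sigma$ agree. The same argument applied to tangent vectors shows that $\Phi_\tau$ is an immersion.

Near $\mu(w)=b$ the map $\Phi_\tau$ parametrizes $\gamma_{t_0}\x\Delta$, and it never changes $w$. Replacing $\Lambda_0\cap\{\mu(w)\le b\}$ by the image of $\Phi_\tau$ therefore gives a Legendrian isotopy $\Lambda_\tau$ starting at $\Lambda_0$.

\emph{Step 3: the loose chart.} On $\{\mu(w)\le\delta\}$, the Legendrian $\Lambda_1$ is exactly $\gamma_T\x\Delta$. On $\{\rho<\pi/2\}$, divide the contact form by $\e\cos\rho$. Use the coordinates of Lemma \ref{lem:gamma}(iii), and divide $x$ and $w$ by $\sqrt{\e\cos\rho}$. We find that $(P,\Lambda_1)$ contains the pair
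$$\big(\R\x\C\x B^{4m}(\delta/\e),\ \Gamma\x\Delta\big).$$
Neither $\Gamma$ nor $\delta$ depends on $\e$. For $\e$ small, Lemma \ref{lem:kink} shows that $\Lambda_1$ is loose, and hence so is $\Lambda_0$. By Theorem \ref{thm:CMP}, $P$ is overtwisted.
\end{proof}

\section{Neighborhoods of tori}\label{sec:tori}

For an exact torus no largeness is required. Let $D^*_\delta T^r=\{|p|<\delta\}\subset T^*(\R^r/\Z^r)$, with the form $p\cdot dq$.

\begin{prop}\label{prop:torus}
For all $\delta>0$ and $r\geq1$, the manifold $N\x D^*_\delta T^r$ is overtwisted.
\end{prop}

\begin{proof}
By Theorem \ref{thm:CMP} and Lemma \ref{lem:prod}(b), $N\x T^*\R^r$ is overtwisted. An overtwisted disk is compact, so after rescaling $(q,p)\mapsto(Lq,p/L)$ we find constants $Z$ and $R$ such that
$$U_Z=\{|z|<Z,\ |q|<R,\ |p|<\delta/2\}\subset N\x T^*\R^r$$
is overtwisted.

We claim that $U_{Z'}$ is overtwisted for every $Z'>0$, with the same $R$. The vector field $\xi=-z\dd_z-\sin\rho\cos\rho\,\dd_\rho$ on $N$ is forward complete, and $\mathcal L_\xi\alpha_N=-\cos^2\rho\cdot\alpha_N$. Its flow $\phi_\tau$ multiplies $z$ by $e^{-\tau}$ and satisfies $\phi_\tau^*\alpha_N=f_\tau\alpha_N$ with $0<f_\tau\le1$. Therefore $(y,q,p)\mapsto(\phi_\tau(y),q,f_\tau(y)p)$ is a contact embedding of $U_Z$ in $U_{e^{-\tau}Z}$, which proves the claim.

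Choose $\eta\in\R^r$ with $|\eta|<\delta/2$ and with components linearly independent over $\mathbb Q$. The map
$$(z,\zeta,q,p)\longmapsto\big(z+\eta\cdot q,\ \zeta,\ q\bmod\Z^r,\ p-\eta\cos\rho\big)$$
preserves the contact form and sends $U_{Z'}$ into $N\x D^*_\delta T^r$. It is injective as soon as $2Z'<|\eta\cdot j|$ for the finitely many nonzero $j\in\Z^r$ with $|j|<2R$.
\end{proof}

\section{Large balls in overtwisted symplectizations}\label{sec:balls}

\subsection{Embedding Weinstein domains}
The next proposition is proved by the argument of \cite[Theorem 7.1]{EM}, started from an overtwisted negative end. For cotangent bundles it is the result of \cite{Mu2}.

\begin{prop}\label{prop:embed}
Let $M$ be an overtwisted contact manifold of dimension $2m-1\geq7$. Let $V$ be a connected Weinstein domain of dimension $2m$ which admits a formal symplectic embedding in $\C^m$. Then $V$ admits an exact symplectic embedding in $SM$.
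\end{prop}

\begin{proof}
Let $W_0=\{s\le1\}\subset SM$ and fix an overtwisted disk in its boundary. Let $W$ be the boundary connected sum of $W_0$ and $V$, formed away from that disk. We can build $W$ one Weinstein handle at a time,
$$W_0\subset W_1\subset\dots\subset W_l=W,$$
beginning with the $0$--handle of $V$ and the connecting $1$--handle. All attaching spheres miss the overtwisted disk, so the handles of index $m$ are attached along loose Legendrians. By placing $V$ in a Darboux ball of $\{s>1\}$, we extend the inclusion of $W_0$ to a formal symplectic embedding $f:W\to SM$.

We correct $f$ handle by handle. Suppose that $f(W_j)$ is a Weinstein subdomain of $SM$, deformation equivalent through $f$ to $W_j$, for a primitive $\la+dH$ with $H$ compactly supported. The backward Liouville flow identifies the complement of the skeleton in $f(W_j)$ with the negative half of the symplectization of $\dd W_j$. So the complement of this skeleton in $SM$ has a negative Liouville end. In this complement, the core of the next handle, continued by the cylinder over its boundary, is a proper formal isotropic embedding.

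A compactly supported isotopy makes it isotropic within its formal class. This follows from Gromov's $h$--principle if the index is less than $m$ \cite[Chapter 7]{CE}, and from Theorem \ref{thm:caps} if the index is $m$. For index one we also adjust the arc so that the primitive has integral zero along it.

Shrink $f(W_j)$ by the backward flow until it misses the support of the isotopy. Extend the isotopy to an ambient one and apply it to $f$, which remains a formal symplectic embedding. By \cite[Lemma 3.1]{EM}, after a compactly supported exact change of primitive, a neighborhood of the union of $f(W_j)$ and the isotropic disk is a Weinstein subdomain obtained by attaching the given handle. This completes the inductive step.

Deformation equivalent Weinstein structures have exact symplectomorphic completions. Thus a rescaled copy of $V$ embeds exactly in $SM$, and the Liouville flow of $SM$ restores its scale.
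\end{proof}

\subsection{A domain of infinite stable width}
Guth proved that if $\Sigma$ is a compact surface of genus one with one boundary component, of any area, then every ball $B^4(R)$ embeds symplectically in $\Sigma\x\C$ \cite[Main Lemma]{Gu}. Products of such surfaces have nonzero intersection form, so Proposition \ref{prop:embed} does not apply to them. A twisted product avoids this obstruction.

\begin{prop}\label{prop:V}
There is a connected Weinstein domain $V_0$ of dimension four which admits a formal symplectic embedding in $\C^2$ and such that $V_0\x\C$ has infinite Gromov width.
\end{prop}

\begin{proof}
Let $F$ be the hexagonal elliptic curve minus a small disk around the origin, and let $\tau$ be its rotation of order six. Let $\Sigma$ be another one-holed torus, with standard generators $a,b$ of its fundamental group. Let $\widetilde\Sigma\to\Sigma$ be the cover defined by the homomorphism to $\Z/6$ with $a\mapsto1$ and $b\mapsto0$. Set
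$$V_0=(F\x\widetilde\Sigma)/(\Z/6),$$
with rounded corners. The action is free, so invariant plurisubharmonic functions on the two factors give $V_0$ a Weinstein structure whose symplectic form is locally the product form. It is a flat $F$--bundle over $\Sigma$, with monodromy $\tau$ along $a$ and trivial monodromy along $b$.

\emph{Width.} Guth's embedding $B^4(R)\to\Sigma\x\C$ lifts to $\widetilde\Sigma\x\C$. The resulting symplectic map $F\x B^4(R)\to V_0\x\C$ is injective, since it covers an injective map and is injective on fibers. Its source contains $F\x D(R/2)\x D(R/2)$. By Guth's lemma for $F$, this contains any given ball once $R$ is large.

\emph{Formal embedding.} The mapping torus $E$ of $\tau$ is the exterior of the trefoil, which embeds in $\R^3$. Thus there is a smooth embedding $V_0\subset E\x S^1\subset\R^4$, which we take to preserve orientation.

The map $\tau_*-1$ has determinant $1$ on $H_1(F;\Z)$. It follows that $H_1(V_0;\Z)=\Z^2$ and that $H_2(V_0;\Z)$ is generated by the tori $y\x b$, where $y$ is a curve in $F$. These tori lie in the product of $F$ and an annulus, so $c_1(V_0)$ vanishes on them. Since $H^2(V_0;\Z)$ is torsion free, $c_1(V_0)=0$. Finally, $V_0$ has the homotopy type of a $2$--complex with torsion free $H^2$, so its almost complex structures with the given orientation are determined up to homotopy by $c_1$. Its own structure is therefore homotopic to the one induced from $\C^2$.
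\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We prove $(2)\Rightarrow(1)\Rightarrow(3)\Rightarrow(5)\Rightarrow(4)\Rightarrow(2)$ and then $(1)\Leftrightarrow(6)$.

\medskip\noindent$(2)\Rightarrow(1)$. Put $m=n+k+1$. Rescaling by the Liouville flow, we may assume that $B^{2m}(a)$ embeds in $X_k\x D(A)$ with $A<1<a$. This embedding is exact because the ball is simply connected. There are contact embeddings
$$N\x B^{2m}(a)\x\C^m\hookrightarrow N\x D(A)\x X_{k+m}\hookrightarrow\R^5\x X_{k+m}\hookrightarrow Y\x\C^{k+m+3}.$$
The first is given by Lemma \ref{lem:prod}(b), the second by Theorem \ref{thm:tube}(a) and Lemma \ref{lem:prod}(a), and the third by Lemma \ref{lem:prod}(c). The source is overtwisted by Theorem \ref{thm:tube}(b), and hence so is the target.

\medskip\noindent$(1)\Rightarrow(3)$. By Theorem \ref{thm:CMP} we may increase $k$, so assume that $k\geq1$ and that $m=n+k$ is even and at least $4$. By Propositions \ref{prop:V} and \ref{prop:embed}, the domain $V=V_0^{m/2}$ embeds in $X_k=X_{k-1}\x\C$. It is compact, so the backward Liouville flow takes it to a rescaled copy $V'\subset X_{k-1}\x D(1)$. The manifold $V'\x\C^{m/2}$ has infinite Gromov width and lies in $X_{k-1+m/2}\x D(1)$.

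\medskip\noindent$(3)\Rightarrow(5)$. Every compact subset of $X_k\x D(1)$ has displacement energy at most $2$ in $X_{k+1}$. After rescaling, $X_{k+1}$ therefore contains balls of capacity $1$ with arbitrarily small displacement energy.

All these balls are Hamiltonian isotopic. Indeed, an embedding $\iota$ is joined through symplectic embeddings to $x\mapsto\psi_{-\log r}(\iota(\sqrt r\,x))$ for every $r\in(0,1]$, and the restrictions of two embeddings to a small enough ball are isotopic. Hence a fixed ball has displacement energy zero. By (H1), any nontrivial commutator of Hamiltonian diffeomorphisms supported in it has norm zero.

\medskip\noindent$(5)\Rightarrow(4)$. A diffeomorphism $\phi\neq\operatorname{id}$ with $\|\phi\|=0$ displaces a small ball.

\medskip\noindent$(4)\Rightarrow(2)$. This follows from (H2) and rescaling.

\medskip\noindent$(1)\Rightarrow(6)$. Increase $k$ so that $n+k\geq4$, and apply Proposition \ref{prop:embed} to the disk cotangent bundle of $T^{n+k}$.

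\medskip\noindent$(6)\Rightarrow(1)$. Let $L\subset X_k$ be an exact torus. The Liouville flow displaces $L$ through exact Lagrangians, so a compactly supported Hamiltonian isotopy displaces it. Gromov's figure-eight construction \cite{Gr,Po} then gives an exact Lagrangian embedding of $L\x S^1$ in $X_k\x\C$. One takes the product of $L$ with a large exact figure-eight curve, and along one branch inserts the suspension of the displacing isotopy before the crossing and its reverse after the crossing.

After rescaling, this torus lies in the interior of $X_k\x D(1/2)$. It has an exactly embedded neighborhood $D^*_\delta T^{n+k+1}$. As before we obtain contact embeddings
$$N\x D^*_\delta T^{n+k+1}\hookrightarrow N\x D(1/2)\x X_k\hookrightarrow\R^5\x X_k\hookrightarrow Y\x\C^{k+3},$$
and the source is overtwisted by Proposition \ref{prop:torus}.

\medskip
The implications $(5)\Rightarrow(4)\Rightarrow(2)$ do not change $k$. Taking $k=0$ in the proofs of $(2)\Rightarrow(1)$ and $(6)\Rightarrow(1)$ gives Remark \ref{rmk:k}.\hfill$\Box$

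\section{Applications}\label{sec:app}

\subsection{Non-squeezing from tightness}
The proof of Theorem \ref{thm:tube} uses no holomorphic curves. It therefore gives a soft passage from contact rigidity to symplectic rigidity, with no loss in the constant.

\begin{coro}
Gromov's non-squeezing theorem in $\C^m$ follows from the fact that the standard Legendrian unknot in $\R^{4m+3}$ is not loose, that is, from the tightness of $\R^{4m+3}$.
\end{coro}

\begin{proof}
Suppose that $B^{2m}(a)$ embeds in $\C^{m-1}\x D(A)$ with $A<1<a$. By Lemma \ref{lem:prod} and Theorem \ref{thm:tube}(a), the manifold $N\x B^{2m}(a)\x\C^m$ embeds in $\R^5\x\C^{2m-1}=\R^{4m+3}$. The unknot is then loose by Theorem \ref{thm:tube}(b).
\end{proof}

\subsection{Symplectizations}
Theorem \ref{thm:main} makes a single number a complete invariant of stable overtwistedness. Note that $SY\x\C^k\x D(1)$ always has Gromov width at least $1$, since $X_k$ contains arbitrarily large balls.

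\begin{coro}
Let $w_k$ be the Gromov width of $SY\x\C^k\x D(1)$. If $Y$ is stably tight, then $w_k=1$ for all $k$. If $Y$ is stably overtwisted, then $w_k=\infty$ for all large $k$.\hfill$\Box$
\end{coro}

The symplectization does not determine the contact manifold, nor even its diffeomorphism type \cite{Co}. However, the second item of Theorem \ref{thm:main} refers only to the symplectic form, and it passes to larger manifolds.

\begin{coro}
Let $Y$ and $Y'$ have the same dimension, and suppose that $SY$ admits a symplectic embedding in $SY'$, not necessarily exact or proper. If $Y'$ is stably tight, so is $Y$. In particular, stable tightness depends only on the symplectomorphism type of the symplectization.\hfill$\Box$
\end{coro}

\end{document}
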